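# The separable quotient problem and the free subset property

Claude

*Autonomous unpublished manuscript*

**Abstract.** The assertion that every infinite-dimensional Banach space has an infinite-dimensional separable quotient is equiconsistent with an ω-Erdős cardinal. It fails whenever $2^{\aleph_0}<\aleph_\omega$, and hence under the Proper Forcing Axiom. Under a covering hypothesis that holds if $0^\#$ does not exist, the assertion is equivalent to the free subset property of $\operatorname{non}(\mathcal M)$, the least size of a nonmeagre set. When it fails, under the same hypothesis, $\operatorname{non}(\mathcal M)$ is the least density of a counterexample.

## 1. Introduction

Scalars are real, and a *separable quotient* is always infinite-dimensional. Let SQP be the assertion that every infinite-dimensional Banach space has a separable quotient.

**Previous results.** Saxon and Sánchez Ruiz [SSR] proved the conclusion for spaces of density less than the bounding number $\mathfrak b$. Śliwa [Sl, Theorem 3] showed that $X$ has a separable quotient if and only if $X^*$ contains a *strongly normal* sequence: unit vectors $f_n$ with $\sum|f_n(x)|<\infty$ on a dense subspace. Kąkol [Ka] showed that such sequences cannot always be extracted from normalized weak\*-null ones. Dodos, Lopez-Abad and Todorcevic [DLT] obtained, from infinitely many strongly compact cardinals, a model in which all spaces of density at least $\aleph_\omega$ have separable quotients.

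The strongest previous result is due to OpenAI [OAI]: SQP holds if $\mathfrak c=2^{\aleph_0}$ is real-valued measurable, and fails under CH. Johnson observed that the properties of that counterexample imply CH; see [Ar]. This leaves open whether SQP needs large cardinals at all, and what decides it when CH fails.

**New results.** An *algebra* on a cardinal $\kappa$ is a countable family of finitary operations on $\kappa$. A set is *free* if none of its elements lies in the subalgebra generated by the others. The *free subset property* $\operatorname{Fr}(\kappa)$ says that every algebra on $\kappa$ has an infinite free set. Write $\operatorname{cof}[\kappa]^\omega$ for the cofinality of the countable subsets of $\kappa$ under inclusion.

**Theorem A.** *Let $X$ be an infinite-dimensional Banach space.*

1. *If $\operatorname{dens}X<\operatorname{non}(\mathcal M)$, then $X$ has a separable quotient.*
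2. *If $\operatorname{Fr}(\kappa)$ holds and $\operatorname{dens}X\ge\kappa$, then $X^*$ contains an unconditional basic sequence, and $X$ has a separable quotient.*

**Theorem B.** *Suppose that $\operatorname{non}(\mathcal M)\le\kappa\le\mathfrak c$, that $\operatorname{cof}[\kappa]^\omega=\kappa$, and that $\operatorname{Fr}(\kappa)$ fails. Then some Banach space of density $\kappa$ has no separable quotient.*

**Theorem C.**

1. *ZFC + SQP is equiconsistent with ZFC + "there is an ω-Erdős cardinal". Indeed, SQP implies that $\mathfrak c$ satisfies $\kappa\to(\omega)^{<\omega}_2$ in $L$.*
2. *Put $\lambda=\operatorname{non}(\mathcal M)$ and suppose $\operatorname{cof}[\lambda]^\omega=\lambda$. This holds if $\lambda=\mathfrak c$, if $\lambda<\aleph_\omega$, or if $0^\#$ does not exist. Then*
$$\mathrm{SQP}\iff\operatorname{Fr}(\lambda).$$
*If these fail, the least density of a counterexample is $\lambda$.*
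3. *SQP fails if $\mathfrak c<\aleph_\omega$, in particular under PFA and Martin's Maximum.*
4. *There is a counterexample of density $\aleph_1$ if and only if $\operatorname{non}(\mathcal M)=\aleph_1$. There is one of density $\mathfrak c$ if and only if $\operatorname{Fr}(\mathfrak c)$ fails.*

I do not know whether the covering hypothesis in (2) can be removed. The other parts do not assume it. Since $\operatorname{Fr}(\aleph_\omega)$ is consistent relative to one measurable cardinal [Ko], Theorem A also reduces the hypothesis of the quotient result of [DLT] to one measurable.

**Methods.** The final change of predual in Theorem B and the use of Dvoretzky's theorem in Theorem A(1) adapt ideas from [OAI]. The auxiliary norm belongs to the tradition of [Sc, GM, Go, ALT], and Lemma 6.2 is modelled on Hagler's tree argument [Ha]. Free sets were applied to long weakly null sequences in [DLT].

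The main new ingredient on the negative side is Proposition 5.1. It allows an arbitrary algebra without infinite free sets to replace the combinatorics of $\omega_1$. On the positive side it is Lemma 3.2, a transfinite approximate Josefson–Nissenzweig theorem.

## 2. Free sets

The arguments in this section are essentially classical [De, DP, Ko].

Consider a structure $(H_\theta,\in,\lhd,\kappa,p)$, where $\theta$ is large and regular, $\lhd$ is a well-order, and $p$ is a parameter. Let $\operatorname{Sk}(A)$ be the elementary submodel of elements definable from members of $A$. An ordinal is identified with its set of predecessors.

Call a sequence $(\alpha_n)$ in $\kappa$ *weakly free* if $\alpha_n\notin\operatorname{Sk}\{\alpha_m:m>n\}$ for all $n$. Applying $\operatorname{Fr}(\kappa)$ to the definable operations gives such a sequence.

**Lemma 2.1.** *If a weakly free sequence exists, there is an increasing sequence in $\kappa$ with*
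$$\alpha_n\notin\operatorname{Sk}(\alpha_n\cup\{\alpha_m:m>n\})\quad\text{for all }n.$$
*In particular, it is free for every algebra definable from $p$.*

*Proof.* Weak freeness has finite character, so there is a lexicographically least weakly free sequence. It is increasing, because deleting a term preserves weak freeness.

Suppose $\alpha_n=t(\bar\beta,\alpha_{n+1},\dots,\alpha_k)$, with $t$ definable and $\bar\beta$ a tuple below $\alpha_n$. By elementarity we can take $\bar\beta\in\operatorname{Sk}\{\alpha_n,\dots,\alpha_k\}$. By weak freeness, some entry $\beta$ of $\bar\beta$ is outside $\operatorname{Sk}\{\alpha_m:m>k\}$. Replacing the block $\alpha_n,\dots,\alpha_k$ by $\beta$ gives a smaller weakly free sequence, a contradiction. ∎

**Lemma 2.2.** *If $\operatorname{Fr}(\kappa)$ fails, there is a family $\mathcal L\subseteq\mathcal P(\kappa)$ such that:*

- *$\mathcal L$ is compact in $2^\kappa$, is closed under intersections, and contains all initial segments of $\kappa$, including $\emptyset$ and $\kappa$;*
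- *$\mathcal L$ has no infinite strictly decreasing sequence;*
- *for finite $s$, the least member $\operatorname{cl}(s)$ of $\mathcal L$ containing $s$ is countable.*

*Proof.* Let $p$ be an algebra with no infinite free set. By Lemma 2.1 there is no weakly free sequence. Put $\operatorname{cl}(\emptyset)=\emptyset$, and $\operatorname{cl}(s)=\operatorname{Sk}(s)\cap[0,\max s]$ for nonempty finite $s$. Let $\mathcal L$ consist of the sets $A$ with $\operatorname{cl}(s)\subseteq A$ for every finite $s\subseteq A$.

The first and third properties are immediate. If $(A_n)$ were strictly decreasing, choose $\alpha_n\in A_n\setminus A_{n+1}$. An increasing subsequence would be weakly free. ∎

**Lemma 2.3.** *If $\kappa\to(\omega)^{<\omega}_2$, then $\operatorname{Fr}(\kappa)$. The property $\operatorname{Fr}(\kappa)$ is preserved by ccc forcing, and it implies that $\kappa\to(\omega)^{<\omega}_2$ holds in $L$.*

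*Proof.* The partition relation gives an increasing sequence of indiscernibles in $\kappa$ for our structure [Kan, Theorem 9.3]. This sequence is weakly free, so Lemma 2.1 applies. In a ccc extension, each operation on $\kappa$ takes its values among those of countably many ground-model operations. This proves preservation.

For the last assertion we use Silver's argument. Let $c:[\kappa]^{<\omega}\to2$ belong to $L$. Take a weakly free sequence for $(L_\theta,\in,\kappa,c)$ and collapse the hulls of its tails. The heights of the collapses, and the $<_L$-positions of the images of $\kappa$ and $c$, are nonincreasing, so they stabilize. An inclusion between consecutive hulls therefore induces an elementary $j:L_\gamma\to L_\gamma$ that fixes the images $\bar\kappa,\bar c$ and has critical point $\delta_0<\bar\kappa$.

Put $\delta_i=j^i(\delta_0)$. Then
$$\bar c(s\cup\{\delta_i,\dots,\delta_{i+k}\})=\bar c(s\cup\{\delta_{i+1},\dots,\delta_{i+k+1}\})\qquad(s\subseteq\delta_i\text{ finite}).$$
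For $i=0$ this holds because $j(s)=s$. Applying $j^i$ to that statement gives the general case. By repeatedly shifting the last consecutive run of a tuple down, we see that $\{\delta_i:i<\omega\}$ is homogeneous for $\bar c$. Thus $c$ has an infinite homogeneous set. By absoluteness of well-foundedness, it has one in $L$. ∎

## 3. Proof of Theorem A

### Small density

We use Bartoszyński's theorem [BJ, §2.4]: given fewer than $\operatorname{non}(\mathcal M)$ functions in $\omega^\omega$, some function is eventually different from each of them.

It has the following consequence. Fix positive integers $w(k)$. Given fewer than $\operatorname{non}(\mathcal M)$ sequences $S$ of subsets of $\omega$ with $|S(k)|\le w(k)$, there is $h$ such that, for each $S$, eventually $h(k)\notin S(k)$. To see this, partition $\omega$ into sets $I_k$ of size $w(k)$, and identify the $k$th copy of $\omega$ with $\omega^{I_k}$. Write $S(k)\subseteq\{s_i:i\in I_k\}$. Choose $g$ eventually different from all the functions $i\mapsto s_i(i)$, and put $h(k)=g|I_k$.

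By [SSR] we may assume $\mathfrak b\le\operatorname{dens}X<\operatorname{non}(\mathcal M)$. Take a dense set $D\subseteq B_X$ and an unbounded family $\mathcal U\subseteq\omega^\omega$, both of size at most $\operatorname{dens}X$. Dvoretzky's theorem gives unit functionals $f_{N,i}$, $i<N$, with $\sum_{i<N}|f_{N,i}(x)|^2\le4\|x\|^2$. For $u\in\mathcal U$ and $x\in D$, the set
$$S_{u,x}(k)=\{i<u(k):|f_{u(k),i}(x)|>2^{-k}\}$$
has at most $4^{k+1}$ elements.

Choose $h$ eventually avoiding each $S_{u,x}$. Then choose $u\in\mathcal U$ with $h(k)<u(k)$ for infinitely many $k$. Along these $k$, the sequence $f_{u(k),h(k)}$ is absolutely summable at every point of $D$. It is strongly normal, so Śliwa's theorem proves (1).

### Large density

The next lemma is the known weak\* strong regularity of duals of spaces without $\ell_1$, which goes back to Bourgain; see [GGMS].

**Lemma 3.1.** *Suppose $X$ does not contain $\ell_1$. Let $\Omega\subseteq B_{X^*}$ be nonempty and weak\* compact, and let $\varepsilon>0$. There are nonempty relatively weak\* open $U_1,\dots,U_N\subseteq\Omega$ such that $N^{-1}\sum U_i$ has norm diameter at most $\varepsilon$.*

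*Proof.* Suppose not. We construct nonempty open sets $U_t$, $t\in2^{<\omega}$, starting with $\Omega$. Given level $n$, choose $x_n\in B_X$ with $2^{-n}\sum_{|t|=n}\operatorname{osc}(x_n,U_t)>\varepsilon$. Choose $U_{t0},U_{t1}$ with closures in $U_t$, on each of which $x_0,\dots,x_n$ oscillate by at most $2^{-n}$, and such that
$$\inf_{U_{t1}}x_n-\sup_{U_{t0}}x_n\ge\operatorname{osc}(x_n,U_t)-\varepsilon/2.$$

For $\rho\in2^\omega$ pick $f_\rho\in\bigcap_nU_{\rho|n}$. The functions $\psi_n(\rho)=f_\rho(x_n)$ are continuous and bounded by one. They satisfy $\int\psi_n(\rho)(2\rho(n)-1)\,d\rho\ge\varepsilon/4$. By Rosenthal's $\ell_1$ theorem, a subsequence converges pointwise, hence in $L_1$. This is impossible, since the Rademacher functions are weak\* null in $L_\infty$. ∎

**Lemma 3.2.** *Suppose $X$ does not contain $\ell_1$. For every limit ordinal $\delta<\operatorname{dens}X$ and every $\varepsilon>0$, there are unit functionals $(g_\alpha)_{\alpha<\delta}$ with*
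$$\limsup_{\alpha\to\delta}|g_\alpha(x)|\le\varepsilon\|x\|\qquad(x\in X).$$

*Proof.* Recursively choose unit functionals $f_\alpha$ and increasing sets $D_\alpha\subseteq B_X$ of size at most $|\alpha|+\aleph_0$. We require that $D_\alpha$ be $1$-norming for $\operatorname{span}\{f_\beta:\beta<\alpha\}$ and that $f_\alpha$ vanish on $D_\alpha$. Then $\|u\|\le\|u-v\|$ whenever $u,v$ are combinations of the $f_\alpha$ and all indices of $u$ precede those of $v$.

If $f_\alpha\to0$ weak\*, we are done. Otherwise there are $x_0\in B_X$, $\eta>0$ and a cofinal $T\subseteq\delta$ with $f_\alpha(x_0)>\eta$ on $T$. Let $\Omega$ be the set of weak\* cluster points of the net $(f_\alpha)_{\alpha\in T}$. Apply Lemma 3.1 with $\varepsilon\eta$. Choose weak\* open sets $O_i$ meeting $\Omega$ with $\overline{O_i}\cap\Omega\subseteq U_i$.

For each $\alpha$, choose $\beta_i\in T\setminus\alpha$ with $f_{\beta_i}\in O_i$. Put $u_\alpha=N^{-1}\sum f_{\beta_i}$, and choose $\alpha'<\delta$ above all the $\beta_i$. Every cluster point of $(u_\alpha)$ lies in $N^{-1}\sum U_i$. Hence every cluster point of $(u_\alpha-u_{\alpha'})$ has norm at most $\varepsilon\eta$. Also $\|u_\alpha-u_{\alpha'}\|\ge\|u_\alpha\|\ge\eta$. Normalize these differences. ∎

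*Proof of Theorem A(2).* An unconditional basic sequence in $X^*$ gives a separable quotient of $X$, by Hagler and Johnson; see [ADK, Proposition 16]. If $X$ contains $\ell_1$, then $X^*$ maps onto $\ell_\infty$, so it contains $\ell_1$ by lifting. Assume therefore that $X$ does not contain $\ell_1$.

Take $(\alpha_n)$ from Lemma 2.1 with parameter $X$. Put
$$\mathcal N_n=\operatorname{Sk}(\alpha_n\cup\{\alpha_m:m>n\}).$$
Let $\delta_n\le\alpha_{n+1}$ be the least ordinal of $\mathcal N_n$ above $\alpha_n$. It is a limit ordinal, and $\mathcal N_n\cap\delta_n=\alpha_n$.

Write $\delta_n=t(\bar\beta,\alpha_{n+1},\dots,\alpha_{k(n)})$, with $\bar\beta$ below $\alpha_n$ and $k(n)>n$. As $\bar\beta$ varies below $\alpha_n$, the least value of this expression that is an ordinal above $\alpha_n$ is $\delta_n$. Therefore
$$\delta_n\in\operatorname{Sk}\{\alpha_n,\dots,\alpha_{k(n)}\}.$$

Choose $n_1<n_2<\cdots$ with $n_{i+1}>k(n_i)$. Take the $\lhd$-least family given by Lemma 3.2 for $\delta_{n_i}$ and $2^{-i-3}$, and let $h_i$ be its term with index $\alpha_{n_i}$. Then $h_i$ is definable from $\alpha_{n_i},\dots,\alpha_{k(n_i)}$. So $h_l\in\mathcal N_{n_i}$ whenever $l\ne i$.

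The family from which $h_i$ was taken belongs to $\mathcal N_{n_i}$. For $x\in B_X\cap\mathcal N_{n_i}$, its terms are at most $2^{-i-2}$ in absolute value at $x$ beyond some index. By elementarity that index can be chosen in $\mathcal N_{n_i}\cap\delta_{n_i}=\alpha_{n_i}$. Thus
$$|h_i(x)|\le2^{-i-2}\qquad(x\in B_X\cap\mathcal N_{n_i}).$$

Let $v=\sum a_ih_i$ be a finite rational combination, and let $u=\sum_{i\in I}a_ih_i$ with $I$ finite. The $\lhd$-least $x\in B_X$ with $u(x)\ge\|u\|/2$ belongs to $\mathcal N_{n_i}$ for every $i\notin I$. Consequently
$$\tfrac12\|u\|\le\|v\|+\tfrac14\max|a_i|.$$
Singleton sets $I$ give $\max|a_i|\le4\|v\|$. It follows that $\|u\|\le4\|v\|$ for every $I$. So $(h_i)$ is an unconditional basic sequence. ∎

## 4. The auxiliary space

In Sections 4–7, fix $\kappa$ as in Theorem B and $\mathcal L$ as in Lemma 2.2. Call the members of $\mathcal L$ *closed*.

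For finite $s\subseteq\kappa$, fix finite sets $\operatorname{cl}_n(s)\supseteq s$, increasing in both $n$ and $s$, with union $\operatorname{cl}(s)$. For example, use $s$ together with the first $n$ elements of a fixed enumeration of each $\operatorname{cl}(t)$, $t\subseteq s$. Since $\kappa\le\mathfrak c$, we can also fix distinct $r_\alpha\in2^\omega$ for $\alpha<\kappa$.

Vectors and functionals in $c_{00}(\kappa)$ are paired as usual. Write $Ax$ for $1_Ax$. Write $x<y$ if the support of $x$ precedes that of $y$. A *block sequence* is a sequence $x_1<x_2<\cdots$ of nonzero finitely supported vectors, and its linear span is a *block subspace*.

An *$n$-cut* is a sequence $B_i=A_i\setminus\bigcup_{l<i}A_l$, $1\le i\le n$, where the $A_i$ are closed. Inclusion–exclusion gives
$$1_{B_i}=\sum_{I\subseteq\{1,\dots,i-1\}}(-1)^{|I|}1_{A_i\cap\bigcap_{l\in I}A_l}.\tag{1}$$
Put $m_j=4^j$, $n_1=8$, and $n_j=m_jn_{j-1}^{2j}$ for $j\ge2$.

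### Coding

A *code* is a tuple $\tau=(\nu;j_1,\dots,j_n;\varphi_1,\dots,\varphi_n)$, where $\nu\ge n\ge1$, the $j_i$ are increasing positive integers, and $\varphi_i:2^\nu\to\mathbb Q$. Fix an injection $\sigma$ from codes to positive integers with $\sigma(\tau)>j_n$. Call $j_n$ the *parent* of $\sigma(\tau)$. This makes the positive integers, which we call *weights*, into a forest.

Let $f_1,\dots,f_n\in c_{00}(\kappa)$ be rational-valued. The code $\tau$ *describes* $(f_i,j_i)_{i\le n}$ if, for each $i$,
$$f_i(\alpha)=\varphi_i(r_\alpha|\nu)\quad\text{for }\alpha\in\operatorname{cl}_n\Big(\bigcup_{l\le n}\operatorname{supp}f_l\Big),\tag{2}$$
and $\operatorname{supp}\varphi_i=\{r_\alpha|\nu:\alpha\in\operatorname{supp}f_i\}$. There is a describing code for every sufficiently large $\nu$.

A finite or infinite sequence $(f_i,j_i)$ is *coded* if each $j_{n+1}$ equals $\sigma(\tau)$ for some $\tau$ describing the first $n$ terms. The first weight is arbitrary.

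*Two distinct infinite coded sequences share only finitely many weights.* Otherwise they share codes with arbitrarily large $n$ and $\nu$, so their weight sequences coincide. For fixed $i$ and large $\nu$, the map $\alpha\mapsto r_\alpha|\nu$ is injective on the union of the supports of their $i$th functionals. The common code then shows that these functionals coincide too.

### The norm

Given a set $K$ of finitely supported rational functionals, put
$$K_j=\Big\{m_j^{-1}\sum_{i=1}^{n_j}B_ig_i:\ g_i\in K,\ (B_i)\text{ an }n_j\text{-cut}\Big\}.$$
A coded sequence is *special* if $f_i\in K_{j_i}$ for all $i$. A *segment* is a functional
$$S=A(f_a+\dots+f_b),$$
where $A$ is closed and $(f_i,j_i)_{i\le b}$ is special. Its weights are $j_a,\dots,j_b$. Segments always come with such a representation. For an interval $W$ of weights, $S^W$ denotes the part of $S$ with weights in $W$. It is a segment or zero.

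From now on, $K$ is the smallest set containing $0$ and all $\pm e_\alpha^*$ that satisfies the following rule.

> **(R)** If $S_1,\dots,S_d$ are segments with pairwise disjoint sets of weights, and all their weights are at least $d$, then $\pm S_1\pm\dots\pm S_d\in K$.

By induction, $K$ is symmetric, is stable under restriction to closed sets, and is bounded by $1$ in the supremum norm. The same holds for $K_j\subseteq K$, with bound $1/m_j$.

Let $Z$ be the completion of $c_{00}(\kappa)$ under $\|x\|=\sup_{f\in K}f(x)$. Then $\|x\|_\infty\le\|x\|\le\|x\|_1$, and $\|Ax\|\le\|x\|$ for closed $A$. In particular, the projections $P_\gamma$ onto initial segments are contractive. So the coefficient functionals of a normalized block sequence have norm at most $2$.

Define norms, increasing in $n$, by
$$|x|_n=\max\Big\{\sum_{i\le n}\|B_ix\|:(B_i)\text{ an }n\text{-cut}\Big\}\qquad(x\in c_{00}(\kappa)).$$
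Then
$$\sup_{f\in K_j}f(x)=|x|_{n_j}/m_j\le\|x\|.\tag{3}$$
Consecutive intervals form cuts. Therefore, if $x_1<\dots<x_n$ and $n\le n_j$,
$$\sum\|x_i\|\le\Big|\sum x_i\Big|_{n_j}\le m_j\Big\|\sum x_i\Big\|.\tag{4}$$

**Lemma 4.1.** *Let $E=\overline{\operatorname{span}}\{e_\alpha^*:\alpha<\kappa\}\subseteq Z^*$. Then $E^*=Z$ canonically and isometrically.*

*Proof.* Since $K\subseteq B_E$, the space $Z$ embeds isometrically in $E^*$. The $P_\gamma$ act contractively on $E$ and on $E^*$. Given $\phi\in E^*$, we show by induction on $\gamma\le\kappa$ that $P_\gamma\phi\in Z$.

Successor steps are clear. At a limit $\gamma$, the bounded net $(P_\beta\phi)_{\beta<\gamma}$ is Cauchy. Otherwise it would have arbitrarily many consecutive increments of norm at least some fixed $\varepsilon>0$. This contradicts (4), extended by continuity, since $n_j/m_j\to\infty$. The limit has the same coordinates as $P_\gamma\phi$, so equals it. ∎

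## 5. Making closed sets act as initial segments

Call a normalized block sequence $(v_k)$ *chained* if $\|Av_k\|\le2^{-k}$ whenever $A$ is closed and omits a point of $\bigcup_{i<k}\operatorname{supp}v_i$.

**Proposition 5.1.** *For every block subspace $Y$, there are a closed set $A_*$ and a block sequence $(y_k)$ in $Y$ such that $y\mapsto A_*y$ is bounded below on $\operatorname{span}(y_k)$ and $(A_*y_k)$ is chained.*

*Proof.* Call a seminorm $q\le\|\cdot\|$ *small* if it is bounded below on no block subspace of $Y$. In that case each block subspace contains a normalized block sequence $(x_k)$ with $q(x_k)\le2^{-k}$, and then $q\le2^{1-k}\|\cdot\|$ on $\operatorname{span}\{x_i:i>k\}$. By diagonalization, given countably many small seminorms, each block subspace has a further one in which all of them tend to zero along every normalized block sequence.

*Step 1: a minimal family.* Let $\Sigma$ be the countable union of the supports in $Y$. Let $\mathcal L_\Sigma$ be the family of traces of closed sets on $\Sigma$. It is compact, metrizable and closed under intersections. It has no infinite strictly decreasing sequence, since intersecting the first $n$ closed sets inducing such a sequence would give one in $\mathcal L$.

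For $s=(\alpha_1,\dots,\alpha_n)\in\Sigma^{<\omega}$, let $\mathcal J_s$ consist of the last terms of chains $A_0\supseteq\dots\supseteq A_n$ in $\mathcal L_\Sigma$ with $\alpha_i\in A_{i-1}\setminus A_i$. Each $\mathcal J_s$ is compact. For $A'\in\mathcal L_\Sigma$ we have
$$A\in\mathcal J_s,\quad A'\subseteq A,\quad\alpha\in A\setminus A'\quad\Longrightarrow\quad A'\in\mathcal J_{s^\frown\alpha}.\tag{5}$$
Put $q_s(x)=\sup_{A\in\mathcal J_s}\|Ax\|$, with $\sup\emptyset=0$.

The seminorm $q_\emptyset$ is the norm of $Y$. By compactness and the chain condition, no infinite sequence has $\mathcal J_s\ne\emptyset$ for all its initial parts $s$. So there is $s$ such that $q_s$ is not small, but every $q_{s^\frown\alpha}$ is small. Passing to a block subspace, assume that $q_s\ge\delta\|\cdot\|$ on $Y$ for some $\delta>0$, and that each $q_{s^\frown\alpha}$ tends to zero along normalized block sequences.

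Fix $j$ with $\delta n_j/m_j>2$, and put $n=n_j$. For a unit vector $x\in Y$, consider the nonempty compact set
$$U(x)=\{A\in\mathcal J_s:\|Ax\|\ge1/n\}.$$

*Step 2: if $(x_k)$ is a normalized block sequence and $U(x_k)\to\Lambda$ in the Hausdorff metric, then $\Lambda$ is finite.*

Suppose not. Take $d=n_l$ with $d/n>m_l$, distinct $A^1,\dots,A^d\in\Lambda$, and $A_k^i\in U(x_k)$ converging to $A^i$. For $i\ne i'$, some fixed $\alpha$ belongs to exactly one of $A_k^i,A_k^{i'}$ for all large $k$. By (5), every member of $\mathcal L_\Sigma$ contained in their intersection then lies in $\mathcal J_{s^\frown\alpha}$.

Let $(B_k^i)_i$ be the cut formed from $(A_k^i)_i$. By (1), $\|B_k^ix_k-A_k^ix_k\|\to0$. Thus $\liminf_k|x_k|_d\ge d/n>m_l$, contrary to (3).

*Step 3: for some $A_*\in\mathcal J_s$, the seminorm $\|A_*x\|$ is not small.*

Suppose all these seminorms are small. For $i=1,\dots,n$, successively choose normalized block sequences $(x_k^i)_k$ such that $U(x_k^i)$ converges to a finite set $\Lambda_i$, and every $U(x_k^i)$ misses $\bigcup_{l<i}\Lambda_l$. Smallness gives the second requirement. Passing to a subsequence and using Step 2 gives the first.

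Now select one vector $z_i$ from each sequence, in the order $i=n,\dots,1$. The compact set $\bigcup_{l>i}U(z_l)$ misses $\Lambda_i$, so it misses $U(x_k^i)$ for large $k$. We can therefore arrange that $z_n<\dots<z_1$ and that the sets $U(z_i)$ are pairwise disjoint. Then $q_s(\sum z_i)\le2$. But (4) gives $q_s(\sum z_i)\ge\delta n_j/m_j>2$, a contradiction.

*Step 4.* Pass to a block subspace on which $y\mapsto A_*y$ is bounded below. If $\alpha\in A_*$ and a closed set $A$ omits $\alpha$, then (5) gives $\|AA_*y\|\le q_{s^\frown\alpha}(y)$. Choose successive $y_k$ with $\|A_*y_k\|=1$ and $q_{s^\frown\alpha}(y_k)\le2^{-k}$ for the finitely many $\alpha\in\bigcup_{i<k}\operatorname{supp}A_*y_i$. Finally, replace $A_*$ by a closed set with that trace on $\Sigma$. ∎

## 6. Estimates on a chained sequence

Our aim is to show that each $K_j$ norms some vector of a given subspace up to a constant independent of $j$.

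Fix a chained sequence $(v_i)$ with span $V$, and put $V_k=\operatorname{span}\{v_i:i>k\}$. For closed $A$,
$$x<y\text{ in }V,\quad y\in V_k,\quad\operatorname{supp}x\not\subseteq A\quad\Longrightarrow\quad\|Ay\|\le2^{1-k}\|y\|.\tag{6}$$

Let $z_1<\dots<z_N$ lie in $V_k$, and write $z_I=\sum_{t\in I}z_t$. For every $I$ and $n$ there are disjoint $I_0,\dots,I_n\subseteq I$, with $|I_0|\le n$, such that
$$|z_I|_n\le\sum_{t\in I_0}|z_t|_n+\sum_{i=1}^n\|z_{I_i}\|+2^{n+2-k}\sum_{t\in I}\|z_t\|.\tag{7}$$

To prove this, take a cut attaining $|z_I|_n$, formed from $A_1,\dots,A_n$. Let $t_i$ be the first $t\in I$ with $\operatorname{supp}z_t\not\subseteq A_i$, or $\infty$ if there is none. Let $I_0$ consist of the finite $t_i$. Put each remaining $t$ into $I_i$ for the least $i$ with $t<t_i$, if such an $i$ exists.

When $t>t_l$, (1) and (6) give $\|B_lz_t\|\le2^{l-k}\|z_t\|$. When $t\in I_i$ with $i\ge1$, we have $B_lz_t=0$ for $l>i$ and $B_iz_t=z_t-\sum_{l<i}B_lz_t$. Summing the errors proves (7).

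**Lemma 6.1.** *For all $n,k$ there is a unit vector $x\in V_k$ with $|x|_n\le3$.*

*Proof.* Choose $j$ with $n\le n_j$ and put $N=4nm_j$. We may assume $k\ge n+4$.

There are $z_1<\dots<z_N$ in $V_k$ whose sum $x$ has norm one and which satisfy $\|z_t\|\le2/N$. Otherwise, by James's blocking argument, any $N^r$ successive unit vectors in $V_k$ would have sum of norm at most $(N/2)^r$. Take $r=2l+1$, with $l$ so large that $N^r\le n_l$. This contradicts the lower bound $N^r/4^l$ from (4).

Now (3) and (7) give $|x|_n\le\frac12+2+\frac12$. ∎

**Lemma 6.2.** *Let $(x_k)$ be a normalized block sequence in $V$. Let $J_1<J_2<\cdots$ be weights, put $W_k=[J_k,J_{k+1})$, and let $\varepsilon>0$. There is an infinite set $M$ such that*
$$\Big|\sum_{t=1}^N(-1)^tS^{W_{k_t}}(x_{k_t})\Big|\le4+\varepsilon N$$
*for every segment $S$ and all $k_1<\dots<k_N$ in $M$.*

*Proof.* Call $S$ *active at $k$* if $|S^{W_k}(x_k)|>\varepsilon$. Its *history at $k$* is the set of ancestors below $J_k$ of any weight of $S^{W_k}$. This set does not depend on the weight chosen.

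Segments with different histories at $k$ have no common weight in $W_k$. By (R), when $J_k>1+1/\varepsilon$, the segments active at $k$ have at most $1/\varepsilon$ histories. Pass to an infinite set $M$ on which these histories are $P_k^1,\dots,P_k^d$, with $d$ fixed, and $P_k^i\to P^i$ pointwise.

For each $k$, choose $h_k\ge1$ such that
$$\operatorname{cl}(s)\cap\operatorname{supp}(x_1+\dots+x_k)\subseteq\operatorname{cl}_{h_k}(s)\qquad(s\subseteq\operatorname{supp}x_k).$$
If $P^i$ is infinite, choose $w_k^i\in P^i$ such that $P^i$ has at least $h_k$ elements in $[J_{k+1},w_k^i)$. Thin out $M$ so that, for all $k<l$ in $M$:

- $2^{2-k}\le\varepsilon$, and every finite $P^i$ lies below $J_k$;
- $P_l^i$ agrees with $P^i$ on $[1,J_{k+1}]$, and also on $[1,w_k^i]$ when $P^i$ is infinite.

*Claim.* Fix $i$ and $k'<k$ in $M$. The number $S^{W_{k'}}(x_{k'})$ is the same for all segments $S$ that have a weight below $J_{k'}$, are active at $k$, and are active with history $P_l^i$ at some $l>k$ in $M$.

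Write such a segment as $S=A(f_a+\dots+f_b)$. Its weights in $[J_{k'},J_l)$ are exactly the elements of $P_l^i$ there. Thus $P^i$ meets $W_k$ and is infinite. Moreover, $w_k^i$ is a weight $j_{n+1}$ of $S$, with $n\ge h_k$.

Put $s=\operatorname{supp}S^{W_k}\cap\operatorname{supp}x_k$. Activity at $k$ gives $\|\operatorname{cl}(s)x_k\|>\varepsilon$. Since $x_k\in V_{k-1}$, (6) implies $\operatorname{supp}x_{k'}\subseteq\operatorname{cl}(s)$. As $s$ is contained both in $A$ and in $\bigcup_{p\le n}\operatorname{supp}f_p$, we obtain
$$\operatorname{supp}x_{k'}\subseteq A\cap\operatorname{cl}_n\Big(\bigcup_{p\le n}\operatorname{supp}f_p\Big).$$
By (2), the code $\sigma^{-1}(w_k^i)$ determines $S^{W_{k'}}$ on $\operatorname{supp}x_{k'}$. This proves the claim.

Denote the common value by $c^i(k',k)\in[-1,1]$, taking zero if there is no such segment. By Ramsey's theorem, shrink $M$ so that each $c^i(k',k)$ is within $\varepsilon$ of a constant $c^i\in[-1,1]$.

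Now fix $S$ and $k_1<\dots<k_N$. The estimate is immediate if $S$ is active at fewer than two of these indices. Otherwise let $k<l$ be the last two active indices, and let $P_l^i$ be the history at $l$.

The terms at $k$, at $l$, and at the window containing the least weight of $S$ contribute at most $3$ in total. Every other term after $k$ is at most $\varepsilon$ in absolute value. The remaining terms before $k$ consist of zeros followed by a consecutive run of numbers within $\varepsilon$ of $c^i$. The alternating sum of that run is at most $1$ plus $\varepsilon$ times its length. ∎

Let $p_J(x)$ be the supremum of $|S(x)|$ over segments whose weights are all at least $J$.

**Lemma 6.3.** *There is $C\ge1$ with the following property. For all $k,J_0$ and $\varepsilon>0$, there are $J\ge J_0$ and a unit vector $x\in V_k$ such that*
$$|x|_{n_j}\le C\quad(j<J),\qquad p_J(x)\le\varepsilon.$$

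*Proof.* By Lemma 6.1, choose a normalized block sequence $(x_k)$ in $V$ and increasing weights $J_k$ with
$$|x_k|_{n_j}\le3\quad(j<J_k),\qquad\|x_k\|_1\sum_{j\ge J_{k+1}}m_j^{-1}\le2^{-k}.$$
Put $W_k=[J_k,J_{k+1})$. If $k\ge h$ and all weights of $S$ are at least $J_h$, then
$$|S(x_k)-S^{W_k}(x_k)|\le\eta_h:=2^{-h}+3\sum_{j\ge J_h}m_j^{-1}.\tag{8}$$
Note that $\eta_h\to0$.

If $\liminf p_{J_k}(x_k)=0$, take $C=3$. Otherwise (8) gives $\delta\in(0,1)$ and, for all large $k$, segments $S_k$ with weights in $W_k$ and $|S_k(x_k)|>\delta$.

Given $N$ and $\varepsilon'>0$, take $M$ from Lemma 6.2 for $\varepsilon'$. Choose $h=k_1<\dots<k_N$ in $M$, with $h$ so large that $S_k$ is defined for $k\ge h$, $J_h\ge N$, and $N\eta_h\le\min(\delta/2,\varepsilon')$. Put
$$x=N^{-1}\sum_t(-1)^tx_{k_t}.$$
By (R), every sum $\sum_t\pm S_{k_t}$ lies in $K$. Choosing suitable signs and using (8), we get $\|x\|\ge\delta/2$. Lemma 6.2 and (8) give $p_{J_h}(x)\le4/N+2\varepsilon'$. Also $|x|_{n_j}\le3$ for $j<J_h$.

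Normalize $x$. Since $N$ and $h$ can be arbitrarily large and $\varepsilon'$ arbitrarily small, $C=6/\delta$ works. ∎

**Lemma 6.4.** *There is $c>0$ such that, for all $j\ge2$ and all $k$, some unit vector $x\in V_k$ and some $f\in K_j$ satisfy $f(x)\ge c$.*

*Proof.* Put $N=n_j$, $n=n_{j-1}$ and $\varepsilon=1/(2m_j)$. We may assume $2^{n+2-k}\le\varepsilon$. By Lemma 6.3, choose unit vectors $z_1<\dots<z_N$ in $V_k$ and integers $j=R_0<J_1<R_1<\dots<J_N<R_N$ such that
$$|z_t|_{n_l}\le C\quad(l<J_t),\qquad p_{J_t}(z_t)\le\frac{\varepsilon}{R_{t-1}},\qquad\|z_t\|_1\sum_{l\ge R_t}m_l^{-1}\le\varepsilon.$$

Let $f=\sum_{i\le d}\pm S_i$ be given by (R). Since the weight sets are disjoint, $f=\sum_lf_l$ with $f_l\in K_l$, and $f_l=0$ for $l<d$. We estimate $f(z_I)$ in three parts.

- *Weights $l\ge J_t$, acting on $z_t$.* They contribute at most $\varepsilon$ if $d\le R_{t-1}$ or $d\ge R_t$. At most one $t$ satisfies neither condition. For that $t$ they contribute at most $1$, because $\sum_{l\ge J_t}f_l\in K$.
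- *Weights $j\le l<J_t$, acting on $z_t$.* By (3), they contribute at most $2C/m_j$.
- *Weights $l<j$, acting on $z_I$.* They contribute at most $\frac13|z_I|_n$, which we estimate by (7).

Since also $\|z_I\|_\infty\le1$, there are disjoint $I_1,\dots,I_n\subseteq I$ with
$$\|z_I\|\le Cn+\frac{3C}{m_j}|I|+\frac13\sum_{i=1}^n\|z_{I_i}\|.$$
Induction on $r$, starting from $\|z_I\|\le|I|$, now gives
$$\|z_I\|\le\Big(3^{-r}+\frac{5C}{m_j}\Big)|I|+2Cn^r\quad\text{for all }I.$$
Take $r=2j$ and $z=\sum_{t\le N}z_t$. Then $\|z\|\le8Cn_j/m_j$. By (3) and (4), some $f\in K_j$ has $f(z)\ge n_j/(2m_j)$. Thus $c=1/(16C)$ works. ∎

We now return to arbitrary subspaces of $Z$.

**Proposition 6.5.** *Let $H_1\supseteq H_2\supseteq\cdots$ be infinite-dimensional subspaces of $Z$. There are $c>0$, vectors $u_{j,k}\in H_k\cap B_Z$, and functionals $f_{j,k}\in K_j$, for $j\ge2$ and $k\ge1$, with $f_{j,k}(u_{j,k})\ge c$. Moreover, for each $\alpha$, we have $u_{j,k}(\alpha)=0$ for all $j$ once $k$ is large enough.*

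*Proof.* Every vector of $Z$ has countable support. Choose linearly independent $w_k\in H_k$ vanishing on the first $k$ points, in fixed enumerations, of each earlier support. Each coordinate is then nonzero for only finitely many $w_k$. Put $G_k=\operatorname{span}\{w_i:i\ge k\}$. It suffices to find $u_{j,k}$ in $G_k$, and only for large $k$.

Let $\gamma\le\kappa$ be least such that $P_\gamma$ is bounded below on some infinite-dimensional subspace $G\subseteq G_1$. It is a limit ordinal, since $P_{\beta+1}-P_\beta$ has rank one. No $P_\beta$ with $\beta<\gamma$ is bounded below on $G\cap G_i$. We can therefore choose recursively $u_i\in G\cap G_i$ and a normalized block sequence $(y_i)$ supported below $\gamma$, with $\|P_\gamma u_i-y_i\|\le2^{-i}$.

Apply Proposition 5.1 and Lemma 6.4 to $\operatorname{span}(y_i)$, and restrict the resulting functionals to the closed set $A_*\cap\gamma$. We obtain $c_1>0$ with the following property. For all $j\ge2$ and $k$, there are a unit vector $y=\sum_{i>k}a_iy_i$ and $f\in K_j$ supported below $\gamma$ with $f(y)\ge c_1$.

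The vector $u=\sum a_iu_i\in G\cap G_k$ satisfies $\|P_\gamma u-y\|\le2^{1-k}$. So $\|u\|$ is bounded independently of $j,k$, and $f(u)\ge c_1/2$ for large $k$. Rescale. ∎

## 7. Proof of Theorem B

An infinite special sequence $b=(f_i,j_i)$ defines a functional $\sum f_i$, also denoted by $b$. Its partial sums lie in $K$ and converge uniformly on $\kappa$. Hence $b\in B_{Z^*}$, and its coordinates belong to $c_0(\kappa)$. The same holds for each of its tails.

### Choosing κ special sequences

Fix a cofinal family $\mathcal D$ of $\kappa$ countably infinite subsets of $\kappa$. For $D\in\mathcal D$, let $\mathcal B_D$ consist of the infinite special sequences with $j_1=2$ and all functionals supported in $D$.

This is the set of branches of a countable tree. Every node has infinitely many immediate successors, since there are infinitely many describing codes and $0\in K_j$. So $\mathcal B_D$ is homeomorphic to the Baire space. Choose a nonmeagre $\Gamma_D\subseteq\mathcal B_D$ of size $\operatorname{non}(\mathcal M)$, and put $\Gamma=\bigcup_D\Gamma_D$. Then $|\Gamma|\le\kappa$.

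**Lemma 7.1.** *For every decreasing sequence $(H_k)$ of infinite-dimensional subspaces of $Z$, there are $b\in\Gamma$ and $u_k\in H_k\cap B_Z$ such that $u_k\to0$ coordinatewise and $\inf_kb(u_k)>0$.*

*Proof.* Apply Proposition 6.5, and choose $D\in\mathcal D$ containing the supports of all $f_{j,k}$. Let $O_k$ be the set of $b\in\mathcal B_D$ with $b(u_{j,k'})\ge c/2$ for some $j$ and some $k'\ge k$. We show that $O_k$ has dense interior.

Given a node of length $n\ge1$, choose an admissible next weight $j$. Choose $k'\ge k$ so large that $u=u_{j,k'}$ vanishes on the supports of $f_1,\dots,f_n$. Append $(f_{j,k'},j)$. Take a finitely supported $u'$ with $\|u-u'\|\le c/4$. Append $(0,j')$, where the admissible weight $j'$ is so large that
$$\|u'\|_1\sum_{l\ge j'}m_l^{-1}\le c/4.$$
On every branch through this node, the tail after the $(n+1)$st term has absolute value at most $c/2$ at $u$. So all these branches belong to $O_k$.

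The nonmeagre set $\Gamma_D$ therefore meets $\bigcap_kO_k$. Any $b$ in this intersection works. ∎

### Changing the predual

Let $F=\overline{\operatorname{span}}(E\cup\Gamma)\subseteq Z^*$, and let $Q:F\to F/E$ be the quotient map. Every member of $F$ has coordinates in $c_0(\kappa)$. By Lemma 4.1,
$$F^*=Z\oplus E^\perp,\qquad E^\perp=(F/E)^*.$$

Take distinct $b_1,\dots,b_d\in\Gamma$. After deleting finitely many terms, their weight sets are disjoint and lie above $d$. By (R), $\|\sum\pm Qb_i\|\le1$ for all signs. Thus $e_b\mapsto Qb$ extends to a contraction $R:c_0(\Gamma)\to F/E$.

Fix an injection $\iota:\Gamma\to\kappa$, and define
$$Tf=\tfrac12R\big((f(e_{\iota(b)}))_{b\in\Gamma}\big)\quad(f\in F),\qquad X=\ker(Q-T).$$
Then $\|T\|\le1/2$. For $h\in E^\perp$ we have $\sum_b|h(b)|\le\|h\|$, and
$$T^*h=\tfrac12\sum_{b\in\Gamma}h(b)e_{\iota(b)}\in Z.\tag{9}$$

The adjoint of $Q-T$ is $h\mapsto h-T^*h$, which is bounded below. By the closed range theorem,
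$$X^\perp=\{h-T^*h:h\in E^\perp\}.$$
Together with (9), this gives $F^*=Z\oplus X^\perp$. So restriction to $X$ identifies $Z$ isomorphically with $X^*$. Under this identification,
$$h|_X=T^*h\qquad(h\in E^\perp).\tag{10}$$

We have $\operatorname{dens}X\le\operatorname{dens}F\le\kappa$. Members of $X$ have countable supports, and no $e_\alpha$ vanishes on $X$. Hence $\operatorname{dens}X=\kappa$.

Suppose that $\pi:X\to Y$ is a quotient map onto a separable infinite-dimensional space, and let $(y_i)$ be dense in $Y$. The spaces
$$H_k=\pi^*(\{y_1,\dots,y_k\}^\perp)\subseteq X^*=Z$$
are decreasing, infinite-dimensional and weak\* closed, and their intersection is zero.

Take $b$ and $(u_k)$ from Lemma 7.1. Let $h$ be a weak\* cluster point of $(u_k)$ in $F^*$. Then $h\in E^\perp$ and $h(b)>0$. Also $h|_X$ is a weak\* cluster point of $(u_k)$ in $X^*$, so it belongs to every $H_k$ and is zero. But by (9) and (10), its coordinate at $\iota(b)$ is $h(b)/2>0$. This contradiction proves Theorem B. ∎

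## 8. Proof of Theorem C

We first record when $\operatorname{cof}[\kappa]^\omega=\kappa$. It holds for $\kappa=\mathfrak c$, since $\mathfrak c^{\aleph_0}=\mathfrak c$. It holds for $\kappa=\aleph_n$, $n\ge1$, by induction. If $0^\#$ does not exist, Jensen's covering theorem gives it for every cardinal of uncountable cofinality. This includes $\operatorname{non}(\mathcal M)$, because countable unions of meagre sets are meagre.

Also, $\operatorname{Fr}(\aleph_n)$ fails for every finite $n$. Indeed, by Kuratowski's free set theorem, some algebra on $\aleph_n$ has no free set of size $n+2$.

**(1)** If SQP holds, Theorem B with $\kappa=\mathfrak c$ gives $\operatorname{Fr}(\mathfrak c)$. By Lemma 2.3, this cardinal satisfies $\kappa\to(\omega)^{<\omega}_2$ in $L$. So $L$ has an ω-Erdős cardinal.

Conversely, let $\kappa$ be the least cardinal with $\kappa\to(\omega)^{<\omega}_2$. It is inaccessible [Kan, §7], so a ccc forcing gives Martin's axiom together with $\mathfrak c=\kappa$. In the extension $\operatorname{non}(\mathcal M)=\kappa$, and $\operatorname{Fr}(\kappa)$ holds by Lemma 2.3. The two parts of Theorem A then cover all densities.

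**(2)** If $\operatorname{Fr}(\lambda)$ holds, Theorem A gives SQP. If it fails, Theorem B gives a counterexample of density $\lambda$, and Theorem A(1) excludes smaller ones.

**(3)** Apply Theorem B with $\kappa=\mathfrak c$. Both PFA and Martin's Maximum imply $\mathfrak c=\aleph_2$.

**(4)** At density $\aleph_1$, combine Theorem A(1) with Theorem B. At density $\mathfrak c$, combine Theorem A(2) with Theorem B. ∎
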